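\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vphi}{\varphi}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{$L^1$-estimates and a Myers theorem for two-forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the fundamental groups of closed Riemannian manifolds with positive Weitzenb\"ock curvature on two-forms are exactly the finitely generated virtually free groups, and we also determine the groups which occur when this curvature is nonnegative. The proof rests on a weighted $L^1$-estimate for the minimal solution of $du=f$. In even dimensions the same estimate gives Gromov's conjectured width bound for the universal cover of a complete manifold with uniformly positive isotropic curvature, provided the Ricci curvature and the volumes of unit balls are bounded below. Neither proviso can be dropped.
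\end{abstract}

\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

The Bochner technique is one of the oldest links between curvature and topology. The Hodge Laplacian on $p$-forms equals $D^*D+W_p$, where $W_p$ is the Weitzenb\"ock curvature, and a closed $n$-manifold with $W_p>0$ has $b_p=0$. For $p=1$ the operator $W_1$ is the Ricci tensor and much more is true: the fundamental group is finite by Myers' theorem, and it is virtually abelian if $W_1\ge0$ (\cite{CG}). For $3\le p\le n-3$ the condition $W_p>0$ puts no restriction on the fundamental group (Remark \ref{rem61}). Since $W_{n-p}$ is conjugate to $W_p$, one case is left: \emph{which groups are fundamental groups of closed manifolds with $W_2>0$, or with $W_2\ge0$?} To our knowledge this has remained open in dimensions $n\ge5$. The closest earlier work under this hypothesis is that of Elworthy and Rosenberg (\cite{ER}), who used domination of the heat semigroup to obtain homological information on the universal cover.

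The problem contains the even-dimensional case of a well-known conjecture. Micallef and Wang (\cite{MW}) showed that positive isotropic curvature implies $W_2>0$ when $n$ is even; for $n=4$ the two conditions coincide. Gromov (\cite{Gr}) conjectured that a manifold with uniformly positive isotropic curvature is macroscopically one-dimensional, and in particular that the fundamental group of a closed one is virtually free (see also \cite{Fr}, \cite{RW}, and the approach proposed in \cite{LN}). The statement on fundamental groups has been settled by Ricci flow with surgery, through the work of Hamilton (\cite{Ha}), Chen, Tang and Zhu (\cite{CTZ}), Brendle (\cite{Br}), Huang (\cite{Hu}), Chen (\cite{Ch}), Cho (\cite{Cho}), and Brendle and Tsiamis (\cite{BT}). Chow and Wang (\cite{CW1}) treated dimensions five and six by minimal surfaces. The Bochner formula on two-forms has been used in this setting for band width estimates (\cite{CZ}) and for a sharp eigenvalue estimate (\cite{CW2}).

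The known proofs of virtual freeness need the full isotropic condition, and the class $W_2>0$ is much larger. It contains $S^3\times S^3$ and the groups $SU(k)$, $k\ge3$, whereas a closed simply connected manifold with positive isotropic curvature is a homotopy sphere (\cite{MM}). We solve the problem for this larger class. \emph{The fundamental groups of closed manifolds with $W_2>0$ are exactly the finitely generated virtually free groups} (Theorem \ref{thm62}). \emph{For $W_2\ge0$ one has to add exactly the finitely generated virtually abelian groups and the virtual surface groups} (Theorem \ref{thm63}). For complete manifolds with $W_2\ge\sigma>0$ we bound the Urysohn $1$-width of the universal cover in terms of $n$, $\sigma$, and lower bounds for the Ricci curvature and the volumes of unit balls (Theorem \ref{thm64}). The method says nothing about isotropic curvature in odd dimensions.

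We use the weighted setting of Ji, Liu and Yu (\cite{JLY}), and our argument resembles their scheme, which has its roots in the work of H\"ormander, Donnelly--Fefferman and Berndtsson on $\bar\partial$. One writes the basic identity for $d$ with a weight $\vphi$, estimates the minimal solution of $du=f$ against a second weight which need not be plurisubharmonic, and extracts topology from the uniformity of the estimate. Here the second weight is a multiple of a distance function. An $L^2$-estimate alone cannot suffice, since the Laplacian on two-forms of $\HH^6$ has a spectral gap. The additional step is to carry the estimate over to $L^1$. It then shows that the electric current between two points is concentrated near \emph{every} path joining them, and this forces the manifold to look like a tree.

Section 1 fixes notation and lists the standard facts we use. Section 2 gives two curvature criteria for exponential decay in $L^1$ of the heat flow on two-forms. The twisted $L^2$-estimate is proved in section 3, and the $L^1$-estimate for minimal solutions in section 4. In section 5 we deduce that every path between the endpoints of a minimizing geodesic passes close to each of its points. The results described above, and the examples showing that they are sharp, are in section 6.

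\section{Preliminaries}

All manifolds are connected and without boundary. Let $(M,ds^2)$ be a complete Riemannian manifold of dimension $n$ with Levi-Civita connection $D$, and let $\{e_i\}$ be a local orthonormal frame with dual coframe $\{\omega^i\}$. For $\vphi\in C^\infty(M)$ we set
$$d\mu=e^{-\vphi}dV,\qquad \delta_\vphi=\delta+\nabla\vphi\lrcorner,\qquad \Box=d\delta_\vphi+\delta_\vphi d,$$
and $Lh={\rm tr}D^2h-\langle\nabla\vphi,\nabla h\rangle$ for functions $h$. All integrals are taken with respect to $\mu$. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the $L^2$ inner product and norm, $\|\cdot\|_U$ for the $L^2$-norm on $U$, and $d_y$ for the distance from $y$. The weighted Weitzenb\"ock formula (cf. Lemmas 7.1 and 7.3 in \cite{JLY}) reads
\begin{equation}\label{eq11}
\Box=D^*D+D_{\nabla\vphi}+W_p+F_\vphi,\qquad F_\vphi=\sum_{i,j}D^2\vphi(e_i,e_j)\,\omega^j\wedge e_i\lrcorner .
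\end{equation}
On two-forms we abbreviate $W_\vphi:=W_2+F_\vphi$.

If $K_{ij}$ is the sectional curvature of $e_i\wedge e_j$, then
\begin{equation}\label{eq12}
\langle W_2(\omega^i\wedge\omega^j),\omega^i\wedge\omega^j\rangle=\sum_{k\ne i,j}(K_{ik}+K_{jk}).
\end{equation}
Hence ${\rm tr}\,W_2$ is $n-2$ times the scalar curvature. If the curvature operator is diagonal in the basis $\omega^i\wedge\omega^j$, so is $W_2$. On a Riemannian product $X\times Y$ we have
\begin{equation}\label{eq13}
W_2=W_2^X\oplus(\Ric^X\otimes1+1\otimes\Ric^Y)\oplus W_2^Y .
\end{equation}
We say that the isotropic curvature is at least $\sigma$ if $K_{13}+K_{14}+K_{23}+K_{24}-2R_{1234}\ge\sigma$ for every orthonormal four-frame. For even $n\ge4$ this implies (\cite{MW})
\begin{equation}\label{eq14}
W_2\ge\tfrac{n-2}{2}\,\sigma .
\end{equation}

By completeness, $\Box$ is essentially self-adjoint on $C_c^\infty$ in every degree (\cite{Che}). So a form $g$ with $g,\Box g\in L^2$ is a limit of forms in $C_c^\infty$ in the graph norm of $\Box$, and
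\begin{equation}\label{eq15}
\|dg\|^2+\|\delta_\vphi g\|^2=(\Box g,g).
\end{equation}
If $W_\vphi\ge w$ for a bounded smooth function $w$, then every two-form $g\in L^2$ satisfies the domination inequality (\cite{HSU}, and Chapter VII of \cite{Gu})
\begin{equation}\label{eq16}
|e^{-t\Box}g|\le e^{t(L-w)}|g| .
\end{equation}

\begin{definition}
Let $\Lambda\ge1$. We call $(M,ds^2,\vphi)$ \emph{$\Lambda$-bounded} if $M$ is complete, $n\ge3$, and everywhere on $M$
$$\Ric\ge-\Lambda,\qquad {\rm vol}\,B(x,1)\ge\Lambda^{-1},\qquad|\vphi|+|d\vphi|\le\Lambda,\qquad W_\vphi\ge-\Lambda .$$
\end{definition}

For $n\ge3$ this holds with some $\Lambda$ whenever a group of isometries preserving $\vphi$ acts cocompactly. From now on $C$ denotes positive constants depending only on $n$ and $\Lambda$, and $C(r)$ may depend on $r$ as well. Since $\mu$ is comparable to the Riemannian volume, the following facts are standard.

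\begin{lemma}\label{lem11}
Let $(M,ds^2,\vphi)$ be $\Lambda$-bounded and $x\in M$.

(i) (Bishop--Gromov) $\mu(B(x,r))\le Ce^{Cr}$, and a subset of $B(x,r)$ with mutual distances $\ge1$ has at most $C(r)$ points.

(ii) (\cite{Bu}) $\inf_{c\in\R}\|h-c\|_{B(x,3)}\le C\|dh\|_{B(x,3)}$ for locally Lipschitz $h$.

(iii) (Varopoulos; see Chapter 3 of \cite{He}) $\|h\|_{L^{2n/(n-2)}}\le C(\|dh\|+\|h\|)$ for compactly supported Lipschitz $h$.

(iv) (Theorem 6.33 in \cite{CC}) There is $\chi\in C_c^\infty(B(x,8))$ with $0\le\chi\le1$, $\chi=1$ on $B(x,4)$ and $|d\chi|+|L\chi|\le C$.
\end{lemma}

\section{Decay of the heat flow on two-forms}

Positivity of curvature will enter only through the following property: for all $t\ge0$ and all two-forms $g\in C_c^\infty$,
$$\|e^{-t\Box}g\|_{L^1}\le\Lambda e^{-t/\Lambda}\|g\|_{L^1}.\eqno{(*)}$$
Both $(*)$ and $\Lambda$-boundedness persist when $\Lambda$ is increased. Our first criterion is the domination argument of \cite{ER}.

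\begin{proposition}\label{pp21}
Let $M$ be complete and $W_\vphi\ge w$ with $w$ smooth and bounded. Suppose that a smooth function $h$ satisfies $1\le h\le A$ and $(-L+w)h\ge\sigma h$ for constants $A,\sigma>0$. Then $(*)$ holds with $\Lambda=\max(A,\sigma^{-1})$. In particular this applies, with $h=1$, if $W_\vphi\ge\sigma$.
\end{proposition}

\begin{proof}
The function $e^{-\sigma t}h$ is a positive supersolution of $\partial_t-L+w$. Minimality of the heat kernel gives $e^{t(L-w)}h\le e^{-\sigma t}h$. By \eqref{eq16} and the symmetry of the kernel,
$$\int|e^{-t\Box}g|\le\int h\,e^{t(L-w)}|g|\le e^{-\sigma t}\int h|g|\le Ae^{-\sigma t}\int|g|.\qedhere$$
\end{proof}

The second criterion needs no strict positivity.

\begin{proposition}\label{pp22}
Suppose that a group of isometries preserving $\vphi$ acts cocompactly on $M$, that $W_\vphi\ge0$, and that $M$ has no nonzero parallel two-form. Then $(*)$ holds for some $\Lambda$.
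\end{proposition}

\begin{proof}
Let $\theta$ be the supremum of $\|e^{-\Box}g\|_{L^\infty}$ over all two-forms $g\in L^2$ with $|g|\le1$. By \eqref{eq16} the semigroup does not increase the $L^\infty$-norm, so $\theta\le1$.

Assume $\theta=1$. Then there are such forms $g_j$ and points $x_j$ with $|e^{-\Box}g_j|(x_j)\to1$, and by cocompactness we may suppose $x_j\to x_0$. By interior parabolic estimates, a subsequence of $e^{-t\Box}g_j$ converges smoothly on compact subsets of $M\times(0,\infty)$. The limit $g$ solves $\partial_tg+\Box g=0$, with $|g|\le1$ and $|g(x_0,1)|=1$. From \eqref{eq11},
$$(\partial_t-L)|g|^2=-2|Dg|^2-2\langle W_\vphi g,g\rangle\le0 .$$
The strong maximum principle gives $|g|\equiv1$ on $M\times(0,1]$, and hence $Dg=0$ there. This contradicts the hypothesis.

Thus $\theta<1$, and $\|e^{-t\Box}g\|_{L^\infty}\le\theta^{\lfloor t\rfloor}\|g\|_{L^\infty}$ on $L^2\cap L^\infty$. As $e^{-t\Box}$ is self-adjoint, $(*)$ follows by duality.
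\end{proof}

\section{A twisted $L^2$-estimate}

In this section $(M,ds^2,\vphi)$ is $\Lambda$-bounded. We insert a twist factor into the basic identity. As with the second weight in section 6 of \cite{JLY}, only its first derivatives appear, so no convexity is required of it.

\begin{lemma}\label{lem31}
Let $g$ be a smooth two-form and $\chi$ a Lipschitz function. Assume either that $\chi$ has compact support, or that $\chi$ is bounded and $g,\Box g\in L^2$. Then
\begin{equation}\label{eq31}
\|D(\chi g)\|^2\le(\Box g,\chi^2g)+\int(\Lambda\chi^2+|d\chi|^2)|g|^2 .
\end{equation}
\end{lemma}

\begin{proof}
In the first case, pair \eqref{eq11} with $\chi^2g$, integrate by parts, and use $W_\vphi\ge-\Lambda$ together with
$$\langle Dg,D(\chi^2g)\rangle=|D(\chi g)|^2-|d\chi|^2|g|^2 .$$
In the second case, apply this to $\eta_j\chi$, where $\eta_j$ is compactly supported, $0\le\eta_j\le1$, $\eta_j=1$ on $B(o,j)$ and $|d\eta_j|\le1/j$. Then let $j\to\infty$.
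\end{proof}

We need two consequences. The first is obtained by Davies' method (\cite{Da}).

\begin{lemma}\label{lem32}
If the two-form $g\in C_c^\infty$ is supported in $B(y,8)$, then
$$\int|e^{-t\Box}g|\,e^{d_y}\le Ce^{Ct}\|g\| .$$
\end{lemma}

\begin{proof}
By Lemma \ref{lem11} (i) there is $a=a(n,\Lambda)>1$ with $\|e^{-(a-1)d_y}\|\le C$. Put $g_t=e^{-t\Box}g$ and $\chi=e^{a\min(d_y,j)}$. By \eqref{eq31},
$$\frac{d}{dt}\|\chi g_t\|^2=-2(\Box g_t,\chi^2g_t)\le2(\Lambda+a^2)\|\chi g_t\|^2 .$$
Integrating and letting $j\to\infty$, we get $\|e^{ad_y}g_t\|\le e^{8a}e^{(\Lambda+a^2)t}\|g\|$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\begin{lemma}\label{lem33}
If a smooth two-form $\beta$ satisfies $\Box\beta=0$ on $B(x,4)$, then
$$\|\delta_\vphi\beta\|_{B(x,3)}\le C\int_{B(x,4)}|\beta| .$$
\end{lemma}

\begin{proof}
Take a Lipschitz function $0\le\chi\le1$ with compact support in $B(x,4)$, with $\chi=1$ on $B(x,3)$ and $|d\chi|\le2$. Set $k=(n+2)/2$ and $I=\|\chi^{k-1}\beta\|$. By \eqref{eq31}, $\|D(\chi^k\beta)\|\le CI$. Kato's inequality and Lemma \ref{lem11} (iii) then give $\|\chi^k\beta\|_{L^{2n/(n-2)}}\le CI$.

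Let $\vartheta=n/(n+2)$. We have $\chi^{k-1}|\beta|=(\chi^k|\beta|)^\vartheta|\beta|^{1-\vartheta}$ and $\frac12=\vartheta\frac{n-2}{2n}+(1-\vartheta)$. By H\"older's inequality,
$$I\le(CI)^{\vartheta}\Big(\int_{B(x,4)}|\beta|\Big)^{1-\vartheta},\qquad\text{so}\qquad I\le C\int_{B(x,4)}|\beta| .$$
It remains to note that $|\delta_\vphi\beta|\le C(|D\beta|+|\beta|)$.
\end{proof}

\section{An $L^1$-estimate for minimal solutions}

Here $(M,ds^2,\vphi)$ is $\Lambda$-bounded and satisfies $(*)$. Let $P$ be the orthogonal projection of the $L^2$ one-forms onto the weakly closed ones. If $\alpha\in C_c^\infty$ is a one-form, then $u=\alpha-P\alpha$ is the minimal $L^2$-solution of $du=d\alpha$.

\begin{proposition}\label{pp41}
We have $\Box\ge\Lambda^{-1}$ on two-forms. For a one-form $\alpha\in C_c^\infty$, the two-form $\beta=\Box^{-1}d\alpha$ is smooth and
$$P\alpha=\alpha-\delta_\vphi\beta,\qquad\|\beta\|+\|D\beta\|\le C\|\alpha\| .$$
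\end{proposition}

\begin{proof}
For $g\in C_c^\infty$, $(*)$ gives $(e^{-t\Box}g,g)\le\Lambda e^{-t/\Lambda}\|g\|_{L^1}\|g\|_{L^\infty}$. Hence the spectral measure of $g$ is supported in $[\Lambda^{-1},\infty)$, and the first claim follows by density.

The form $\beta$ is smooth by ellipticity. By \eqref{eq15},
$$\|d\beta\|^2+\|\delta_\vphi\beta\|^2=(\Box\beta,\beta)=(\alpha,\delta_\vphi\beta),$$
so $(\Box\beta,\beta)\le\|\alpha\|^2$. This bounds $\|\beta\|$, and \eqref{eq31} with $\chi=1$ bounds $\|D\beta\|$.

Next, $d\beta\in L^2$ and $\Box d\beta=d\Box\beta=0$. Thus \eqref{eq15} gives $\delta_\vphi d\beta=0$, that is, $d\delta_\vphi\beta=d\alpha$. So $\alpha-\delta_\vphi\beta$ is closed. Finally, $\delta_\vphi\beta$ is an $L^2$-limit of forms $\delta_\vphi\beta_j$ with $\beta_j\in C_c^\infty$, and is therefore orthogonal to the closed forms.
\end{proof}

Fix a maximal subset $N\subset M$ with mutual distances $\ge1$. The balls $B(x,1)$, $x\in N$, cover $M$. We write $B_x=B(x,3)$.

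\begin{theorem}\label{thm41}
There is $\eps=\eps(n,\Lambda)\in(0,1)$ such that, for every $y\in N$ and every one-form $\alpha\in L^2$ vanishing outside $B_y$,
\begin{equation}\label{eq41}
\sum_{x\in N}e^{\eps d(x,y)}\|P\alpha\|_{B_x}\le C\|\alpha\| .
\end{equation}
\end{theorem}

\begin{proof}
By density and Fatou's lemma we may assume $\alpha\in C_c^\infty(B_y)$. Let $\beta=\Box^{-1}d\alpha$, and let $\chi$ be the function of Lemma \ref{lem11} (iv) centered at $y$. Since $(1-\chi)d\alpha=0$,
$$g:=\Box\big((1-\chi)\beta\big)=(L\chi)\beta+2D_{\nabla\chi}\beta .$$
This form is smooth and supported in $B(y,8)$, and $\|g\|_{L^1}\le C\|g\|\le C\|\alpha\|$ by Proposition \ref{pp41}. With $g_t=e^{-t\Box}g$ we have
$$(1-\chi)\beta=\Box^{-1}g=\int_0^\infty g_t\,dt .$$
By H\"older's inequality, $(*)$ and Lemma \ref{lem32},
$$\int|g_t|e^{\eps d_y}\le\Big(\int|g_t|\Big)^{1-\eps}\Big(\int|g_t|e^{d_y}\Big)^{\eps}\le Ce^{-(1-\eps)t/\Lambda+\eps Ct}\|\alpha\| .$$
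Choose $\eps$ so small that the exponent is at most $-t/(2\Lambda)$. Integrating in $t$, and using the $L^2$-bound for $\beta$ on $B(y,8)$, we obtain
\begin{equation}\label{eq42}
\int|\beta|e^{\eps d_y}\le C\|\alpha\| .
\end{equation}

If $d(x,y)\ge7$, then $\alpha=0$ and $\Box\beta=0$ on $B(x,4)$, and Lemma \ref{lem33} gives
$$e^{\eps d(x,y)}\|P\alpha\|_{B_x}\le C\int_{B(x,4)}|\beta|e^{\eps d_y}.$$
The balls $B(x,4)$, $x\in N$, have multiplicity at most $C$. So by \eqref{eq42} these terms add up to at most $C\|\alpha\|$. There are at most $C$ other terms, and for them we use $\|P\alpha\|\le\|\alpha\|$.
\end{proof}

\section{A bottleneck theorem}

We keep the assumptions and notation of section 4. The next lemma replaces a path by a one-form supported near it. For $x\in N$, let $\bar h(x)$ be the mean value of a function $h$ over $B(x,1)$.

\begin{lemma}\label{lem51}
Let $x',x''\in N$, and let $c$ be a continuous path from a point of $B(x',1)$ to a point of $B(x'',1)$. There is a finite sum $\tau=\sum_i\tau_i$ of one-forms such that
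\begin{equation}\label{eq51}
(dh,\tau)=\bar h(x'')-\bar h(x')\quad\text{for all locally Lipschitz }h .
\end{equation}
Here $\|\tau_i\|\le C$, $\tau_i$ vanishes outside $B_{x_i}$, and the $x_i$ are distinct points of $N$ with $d(x_i,c)<1$.
\end{lemma}

\begin{proof}
The image of $c$ is connected. So there are distinct points $x'=x_0,\dots,x_k=x''$ of $N$ whose unit balls meet $c$, with $d(x_i,x_{i+1})<2$. Both $B(x_i,1)$ and $B(x_{i+1},1)$ lie in $B_{x_i}$ and have measure at least $1/C$. By Lemma \ref{lem11} (ii),
$$|\bar h(x_{i+1})-\bar h(x_i)|\le C\|dh\|_{B_{x_i}} .$$
The Riesz representation theorem gives $\tau_i\in L^2(B_{x_i})$ with $\|\tau_i\|\le C$ and $(dh,\tau_i)=\bar h(x_{i+1})-\bar h(x_i)$. Extend $\tau_i$ by zero and sum over $0\le i<k$.
\end{proof}

\begin{theorem}\label{thm51}
Let $(M,ds^2,\vphi)$ be $\Lambda$-bounded, satisfy $(*)$, and have $H^1(M,\R)=0$. There is $R=R(n,\Lambda)$ with the following property. If $m$ is a point of a minimizing geodesic segment $\gamma$, then every continuous path joining the endpoints of $\gamma$ comes within distance $R$ of $m$.
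\end{theorem}

\begin{proof}
Let $c_0$ be such a path and put $2\ell=d(m,c_0)$. We have to bound $\ell$, and may assume $\ell\ge1$. Parametrize $\gamma$ by arc length with $\gamma(0)=m$; its domain contains $[-2\ell,2\ell]$. The points $a=\gamma(-\ell)$ and $b=\gamma(\ell)$ are joined by $c_1=\gamma|_{[-\ell,\ell]}$. They are also joined by the path $c_2$ made of $c_0$ and the rest of $\gamma$. We have
\begin{equation}\label{eq52}
d(\gamma(s),c_2)\ge\ell-|s|\quad\text{for }|s|\le\ell .
\end{equation}
Choose $x',x''\in N$ with $d(a,x')<1$ and $d(b,x'')<1$. Let $\tau^1,\tau^2$ be the forms given by Lemma \ref{lem51} for $c_1,c_2$.

Step 1. The two forms have the same projection. Indeed, for a one-form $\alpha\in C_c^\infty$, the form $P\alpha$ is smooth and closed, so $P\alpha=dh$ for a smooth function $h$. By \eqref{eq51}, $(\alpha,P\tau^1)=(dh,\tau^1)=(dh,\tau^2)=(\alpha,P\tau^2)$. Set
$$T:=P\tau^1=P\tau^2 .$$

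Step 2. We bound $T$ from below. The function $\rho=\max(2\ell-d_b,0)$ is $1$-Lipschitz and compactly supported, so $Pd\rho=d\rho$. Moreover $\bar\rho(x'')\ge2\ell-2$ and $\bar\rho(x')\le2$. Therefore
\begin{equation}\label{eq53}
2\ell-4\le(d\rho,\tau^1)=(d\rho,T)\le\int|T|\le C\sum_{y\in N}\|T\|_{B_y} .
\end{equation}

Step 3. Away from $c_1$ we use $T=P\tau^1$. By Lemma \ref{lem11} (i), $\tau^1$ has at most $C\ell$ summands. Applying \eqref{eq41} to each of them, we get for every $r\ge1$
\begin{equation}\label{eq54}
\sum_{y\in N,\ d(y,c_1)>r}\|T\|_{B_y}\le C\ell e^{-\eps r}.
\end{equation}

Step 4. Near $c_1$ we use $T=P\tau^2$. Let $y\in N$, and let $\alpha$ vanish outside $B_y$ with $\|\alpha\|=1$. The points $x_i$ belonging to $\tau^2$ are distinct and satisfy $d(x_i,y)\ge d(y,c_2)-1$. Hence \eqref{eq41} gives
$$|(\alpha,T)|=|(P\alpha,\tau^2)|\le C\sum_i\|P\alpha\|_{B_{x_i}}\le Ce^{-\eps d(y,c_2)} .$$
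Thus $\|T\|_{B_y}\le Ce^{-\eps d(y,c_2)}$, whatever the length of $c_2$. If $d(y,c_1)\le r$, there is an integer $j$ with $|j|\le\ell$ and $d(y,\gamma(j))\le r+1$, and then $d(y,c_2)\ge\ell-|j|-r-1$ by \eqref{eq52}. Each $j$ serves at most $C(r)$ points $y$, so
\begin{equation}\label{eq55}
\sum_{y\in N,\ d(y,c_1)\le r}\|T\|_{B_y}\le C(r)\sum_{|j|\le\ell}e^{-\eps(\ell-|j|)}\le C(r).
\end{equation}

By \eqref{eq53}, \eqref{eq54} and \eqref{eq55}, we have $2\ell-4\le C\ell e^{-\eps r}+C(r)$. Fix $r=r(n,\Lambda)$ with $Ce^{-\eps r}\le1$. Then $\ell\le4+C(r)$.
\end{proof}

The Urysohn $1$-width $UW_1(M)$ is the infimum of all $w$ such that $M$ has an open cover of multiplicity at most two by sets of diameter at most $w$. The following use of distance spheres goes back to \cite{GL}.

\begin{corollary}\label{cor51}
Under the hypotheses of Theorem \ref{thm51}, $UW_1(M)\le4R+8$.
\end{corollary}

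\begin{proof}
Fix $o\in M$. The components of the sets $A_k=\{k-1<d_o<k+1\}$, $k=0,1,\dots$, form an open cover of multiplicity at most two. Let $x,z$ lie in one component of $A_k$. If $d_o(x)\le R+3$, then $d(x,z)\le2R+8$.

Otherwise take $m$ on a minimizing geodesic from $o$ to $x$ with $d(m,x)=R+3$. Then $d(m,A_k)>R$. Go from $o$ to $z$ along a minimizing geodesic, and then to $x$ inside $A_k$. By Theorem \ref{thm51}, the first part of this path contains a point $m'$ with $d(m,m')\le R$. Now $d(m',z)=d_o(z)-d_o(m')\le2R+5$, and so $d(x,z)\le4R+8$.
\end{proof}

We call an action \emph{geometric} if it is isometric, properly discontinuous and cocompact. A finite kernel is allowed.

\begin{corollary}\label{cor52}
Under the hypotheses of Theorem \ref{thm51}, a group acting geometrically on $M$ is finitely generated and virtually free.
\end{corollary}

\begin{proof}
The conclusion of Theorem \ref{thm51} for midpoints is Manning's bottleneck property. A geodesic space with this property is quasi-isometric to a simplicial tree (Theorem 4.6 in \cite{Ma}). By the \v{S}varc--Milnor lemma, the group is finitely generated and quasi-isometric to $M$. A finitely generated group quasi-isometric to a tree is virtually free (see \cite{An}).
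\end{proof}

\section{Geometric applications}

We begin with the analogue of Myers' theorem. It allows a weight and some negative curvature; compare \cite{Li} for one-forms.

\begin{theorem}\label{thm61}
Let $(M,ds^2)$ be a closed Riemannian manifold of dimension $n\ge3$, let $\vphi\in C^\infty(M)$, and let $w_0(x)$ be the least eigenvalue of $W_2+F_\vphi$ at $x$. Then $\pi_1(M)$ is virtually free in each of the following cases.

(i) The first eigenvalue of $-L+w_0$ on $M$ is positive. This holds if $w_0\ge0$ and $w_0>0$ at one point.

(ii) $w_0\ge0$, and the universal cover $\widetilde M$ has no nonzero parallel two-form.
\end{theorem}

\begin{proof}
The universal cover is $\Lambda$-bounded for some $\Lambda$. In case (i), choose a smooth $w\le w_0$ so close to $w_0$ that $-L+w$ has first eigenvalue $\sigma>0$. Proposition \ref{pp21}, applied to the lift of a first eigenfunction $h\ge1$, gives $(*)$ on $\widetilde M$. In case (ii), $(*)$ follows from Proposition \ref{pp22}. Now apply Corollary \ref{cor52}.
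\end{proof}

For the converse statements we use a familiar way of making an action free (cf. \cite{Wi}).

\begin{lemma}\label{lem61}
Suppose that a virtually torsion-free group $\Gamma$ acts geometrically on a simply connected manifold $X$ with $W_2>0$ (resp. $W_2\ge0$). Then $\Gamma$ is the fundamental group of a closed manifold with $W_2>0$ (resp. $W_2\ge0$).
\end{lemma}

\begin{proof}
Let $\Gamma_0$ be a torsion-free normal subgroup of finite index, and embed $\Gamma/\Gamma_0$ in $Y=SU(k)$, $k\ge2$. A bi-invariant metric on $Y$ has positive Ricci curvature. Its $W_2$ is a positive multiple of the Casimir operator of $\bigwedge^2\mathfrak{su}(k)$. This representation has no invariant vectors, so $W_2^Y>0$. By \eqref{eq13}, $X\times Y$ satisfies the required curvature condition once $Y$ is scaled down. Finite subgroups of $\Gamma$ inject into $Y$, so the diagonal action, by left translations on $Y$, is free. Take $(X\times Y)/\Gamma$.
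\end{proof}

\begin{theorem}\label{thm62}
A group is the fundamental group of a closed Riemannian manifold of dimension at least three with $W_2>0$ if and only if it is finitely generated and virtually free.
\end{theorem}

\begin{proof}
Necessity is Theorem \ref{thm61} with $\vphi=0$. For sufficiency we form an equivariant connected sum of round spheres, in the spirit of \cite{MW}.

We first construct the neck. For $q\ge4$, the metric $f(t)^2(dt^2+ds^2_{S^{q-1}})$ has diagonal curvature operator. Its radial and tangential sectional curvatures $K_r,K_s$ satisfy
$$K_r+K_s=\frac{f-f''}{f^3},\qquad K_s=\frac{f^2-f'^2}{f^4}.$$
By \eqref{eq12}, the eigenvalues of $W_2$ are $(q-2)(K_r+K_s)$ and $2K_r+2(q-3)K_s$. They are positive if
\begin{equation}\label{eq61}
f''<f\quad\text{and}\quad|f'|<f .
\end{equation}
Translates of ${\rm sech}\,t$, which describe the unit sphere, satisfy \eqref{eq61}, and so do their sums. Let $\zeta\ge0$ be smooth with $\zeta=0$ on $(-\infty,2]$ and $\zeta=1$ on $[3,\infty)$, and put
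$$f(t)=\zeta(A+t)\,{\rm sech}(t-A)+\zeta(A-t)\,{\rm sech}(t+A).$$
On $A-3\le|t|\le A-2$, the term being cut off tends to zero in $C^2$ as $A\to\infty$. So \eqref{eq61} holds for large $A$. We obtain a rotationally symmetric neck with $W_2>0$ which joins two unit spheres, from each of which a ball of radius $\arcsin({\rm sech}\,2)<\pi/4$ has been removed.

Now let $\Gamma$ be finitely generated and virtually free. It acts on a locally finite tree $\mathcal T$ with finite stabilizers and finite quotient (\cite{KPS}). After subdivision, the action preserves the two classes of the bipartition. Let $\Gamma_0$ be a free normal subgroup of finite index, and let $E$ be the finite set of $\Gamma_0$-orbits of edges. Since $\Gamma_0$ fixes no vertex, distinct edges at a vertex lie in distinct orbits.

The group $\Gamma$ acts on the unit sphere $S$ of $\R^E\oplus\R^5$ by permuting the basis of $\R^E$. For an edge $e$, let $p_e\in S$ be the basis vector of its orbit. Take a copy $\{v\}\times S$ for each vertex $v$. For each edge $e=vv'$, join the two copies by the neck at $(v,p_e)$ and $(v',p_e)$, with cross-section the unit sphere of $p_e^\perp$. The removed balls are disjoint, and the resulting manifold $X$ is simply connected with $W_2>0$. The action $\gamma(v,x)=(\gamma v,\gamma x)$ extends over the necks to a geometric action on $X$. Lemma \ref{lem61} completes the proof.
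\end{proof}

Next comes the counterpart of the Cheeger--Gromoll theorem.

\begin{theorem}\label{thm63}
A group $\Gamma$ is the fundamental group of a closed Riemannian manifold $M$ with $W_2\ge0$ if and only if it is finitely generated and has a subgroup of finite index which is free, abelian, or the fundamental group of a closed orientable surface of genus at least two. In the last case $\widetilde M$ is the Riemannian product of a surface and a compact manifold.
\end{theorem}

\begin{proof}
Let $W_2\ge0$ and $\Gamma=\pi_1(M)$. If $\Ric\ge0$, then $\Gamma$ is virtually abelian by \cite{CG}. Otherwise write $\widetilde M=X\times Y$, where $X$ is an irreducible de Rham factor with a direction of negative Ricci curvature, and $Y$ may be a point. By \eqref{eq13}, $W_2^X\ge0$ and $\Ric^Y$ has a positive lower bound. So $Y$ is compact.

If $X$ is compact, then $\Gamma$ is finite. If not, $X$ is the only noncompact de Rham factor. Hence $\Gamma\subset{\rm Isom}(X)\times{\rm Isom}(Y)$, and $\Gamma$ acts geometrically on $X$. There are three cases.

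Case 1. $\dim X\ge3$ and $X$ has no nonzero parallel two-form. Then $\Gamma$ is virtually free by Proposition \ref{pp22} and Corollary \ref{cor52}.

Case 2. $\dim X\ge3$ and $X$ has a nonzero parallel two-form. By irreducibility, a multiple $\omega$ of it is a K\"ahler form. Since $X$ is not Ricci-flat, it is not hyperk\"ahler, so $\omega$ is unique up to sign. A subgroup $\Gamma'$ of index at most two therefore acts holomorphically, and $X/\Gamma'$ is a compact K\"ahler orbifold.

The harmonic part of its Ricci form is a real $(1,1)$-form, which is parallel because $W_2^X\ge0$. By irreducibility it equals $\lambda\omega$. The scalar curvature is a positive multiple of ${\rm tr}\,W_2^X$, so $\lambda\ge0$. Yau's solution of the Calabi conjecture holds on compact K\"ahler orbifolds (\cite{Fa}). It yields a $\Gamma'$-invariant K\"ahler metric on $X$ with Ricci form $\lambda\omega$. Thus the closed manifold $(X\times Y)/\Gamma'$ admits a metric with $\Ric\ge0$, and $\Gamma$ is virtually abelian.

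Case 3. $\dim X=2$. By uniformization, the image of $\Gamma$ in ${\rm Isom}(X)$ contains with finite index the fundamental group of a closed orientable surface of genus at least one. The kernel is finite. Passing to its centralizer, we find a subgroup of finite index in $\Gamma$ which is a central extension of such a surface group $G$ by a finite abelian group $Z$. The extension class in $H^2(G,Z)\cong Z$ vanishes on a subgroup of index $|Z|$ in $G$. So $\Gamma$ contains a surface group of genus at least one with finite index.

A surface group of genus at least two is neither virtually free nor virtually abelian. It can therefore arise only in Case 3, which proves the last assertion.

For the converse, virtually free groups are covered by Theorem \ref{thm62}. A finitely generated virtually abelian group acts geometrically on some $\R^d$ (see \cite{Wi}), and a virtual surface group of genus at least two acts geometrically on $\HH^2$ (\cite{Ke}). Both spaces have $W_2=0$, so Lemma \ref{lem61} applies.
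\end{proof}

\begin{remark}\label{rem61}
(i) By \eqref{eq14}, Theorem \ref{thm62} contains the even-dimensional case of the conjecture of Gromov and Fraser on fundamental groups. That case is known from the works cited in the introduction. The present proof uses neither Ricci flow nor minimal surfaces.

(ii) For $3\le p\le n-3$, the product $S^{n-2}\times\R^2$ has $W_p>0$. By Hoelzel's theorem (\cite{Ho}), this condition is then preserved by surgeries of codimension at least $n-1$. So every finitely presented group occurs, and Theorem \ref{thm62} has no analogue in these degrees.
\end{remark}

We now turn to Gromov's width conjecture. No compactness and no upper curvature bound is assumed.

\begin{theorem}\label{thm64}
Let $(M,ds^2)$ be a complete Riemannian manifold of dimension $n\ge4$ with $\Ric\ge-\Lambda$ and ${\rm vol}\,B(x,1)\ge\Lambda^{-1}$ for all $x$. Let $\sigma>0$, and suppose either that $W_2\ge\sigma$, or that $n$ is even and the isotropic curvature is at least $\sigma$. Then
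$$UW_1(\widetilde M)\le C(n,\Lambda,\sigma).$$
If $H^1(M,\R)=0$, the same bound holds for $M$.
\end{theorem}

\begin{proof}
By \eqref{eq14} we have $W_2\ge\sigma$ in both cases. The hypotheses pass to $\widetilde M$, since a ball in $\widetilde M$ projects onto the ball of the same radius in $M$. Apply Proposition \ref{pp21} and Corollary \ref{cor51} with $\vphi=0$.
\end{proof}

Our last result shows that both lower bounds are needed. Flexibility under positive isotropic curvature is studied in \cite{CW2}, and we claim no priority for the failure of the unconditional width bound.

\begin{proposition}
For every $n\ge4$, the manifold $\R^2\times S^{n-2}$ carries two complete metrics with isotropic curvature at least $\frac12$ and $UW_1=\infty$. The first has sectional curvature at least $-1$. For the second, the volumes of unit balls have a positive lower bound.
\end{proposition}

\begin{proof}
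Let $r$ be the distance from a point of $\HH^2$. A curvature tensor with vanishing Weyl part and Schouten eigenvalues $a_i$ has $K_{ij}=a_i+a_j$. Its isotropic curvature is at least twice the sum of the four smallest $a_i$.

The first metric is $ds^2_{\HH^2}+f^2ds^2_{S^{n-2}}$ with $f=\frac12(\cosh r)^{-1/2}$. Its curvature operator is diagonal. With $e_1=\partial_r$ and distinct $i,j\ge3$,
$$K_{12}=-1,\quad K_{1i}=\kappa:=\tfrac12-\tfrac34\tanh^2r,\quad K_{2i}=\tfrac12,\quad K_{ij}\ge\tfrac{15}4 .$$
Put $a=\frac34+\frac\kappa2\in[\frac58,1]$. The curvature tensor is the sum of the Weyl-free tensor with Schouten eigenvalues $\kappa-a,\frac12-a,a,\dots,a$ and a positive multiple of the curvature tensor of the product $\R^2\times S^{n-2}$. The four smallest eigenvalues add up to $\frac12+\kappa\ge\frac14$.

The second metric is $s^{-1}ds_0^2$, where $ds_0^2=ds^2_{\HH^2}+ds^2_{S^{n-2}}$ and $s=3+\log\cosh r$. It is conformally flat, and it is complete because $\int^\infty s^{-1/2}dr=\infty$. With $\xi=\tanh r$, its Schouten eigenvalues are
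$$a_1=-\frac s2+\frac{1-\xi^2}2-\frac{3\xi^2}{8s},\qquad a_2=-\frac s2+\frac12-\frac{\xi^2}{8s},\qquad a_3=\dots=a_n=\frac s2-\frac{\xi^2}{8s}.$$
Here $a_1,a_2<0<a_3$, and $a_1+a_2+2a_3\ge\frac12-\frac3{4s}\ge\frac14$. The function $s$ is $1$-Lipschitz for $ds_0^2$. So the unit ball about a point with $s=s_0$ contains the $ds_0^2$-ball of radius $\frac12\sqrt{s_0}$, on which $s_0/2\le s\le2s_0$. Since $ds_0^2$ is homogeneous with exponential volume growth, the volumes of unit balls have a positive lower bound.

For both metrics a slice $\R^2\times\{\rm pt\}$ is a complete negatively curved plane, and its inclusion preserves distances. The inverse of its exponential map is a $1$-Lipschitz homeomorphism onto the Euclidean plane. By Lebesgue's covering theorem, $UW_1=\infty$.
\end{proof}

\end{document}
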